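# Constant mean curvature tubes of every large mean curvature in arbitrary Riemannian manifolds and convex bodies

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every closed Riemannian manifold of dimension at least three contains, for every sufficiently large $H$, at least $cH$ distinct closed immersed hypersurfaces of constant mean curvature $H$. They are embedded if the manifold is not simply connected. No nondegeneracy is assumed, and no resonant values of $H$ are excluded. Likewise, every smooth convex body contains at least $cH$ embedded free boundary tubes of constant mean curvature $H$.

## 1. Introduction

How many closed hypersurfaces of a given constant mean curvature (CMC) $H$ must a closed manifold $(M^{n+1},g)$ contain? Throughout, $n\ge2$, all data are smooth, and $H$ is the sum of the principal curvatures.

### Previous results

For an arbitrary metric, Zhou and Zhu [ZZ] found one almost embedded example for every $H$ when $n\le6$. Dey [D] proved that the number of examples, allowing small singular sets when $n\geq 7$, is at least $cH^{-1/(n+1)}$. It therefore tends to infinity as $H\to0$. For $H\to\infty$, the best general bound I know is a constant: Pacard and Xu [PX], extending work of Ye [Y], found as many small CMC spheres as the Lusternik–Schnirelmann category of $M$. See Mazurowski and Zhou [MZ] for a recent account of the multiplicity problem.

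Tubes of large mean curvature have been constructed under extra hypotheses.

* Mazzeo and Pacard [MP] built them around a **nondegenerate** simple closed geodesic, for $H$ **outside a sequence of resonance gaps**. The extension to minimal submanifolds in [MMP] has the same two restrictions.
* Ma [Ma] built Delaunay-type tori around a **nondegenerate** simple closed geodesic in **dimension three**. For each Delaunay parameter he obtains two tori along a sequence of values of $H$.
* Bettiol and Piccione [BP] treated metrics of cohomogeneity one.

In the free boundary problem, Fall and Mahmoudi [FM] built half-tubes along nondegenerate minimal submanifolds *of the boundary*, again with gaps. CMC annuli are known in balls and certain rotational domains; see [CFM, FSS]. Minimal annuli in strictly convex domains of $\mathbb R^3$ are treated in [MNS].

### New results

**Theorem A.** Let $(M^{n+1},g)$ be any closed connected Riemannian manifold. There are $c,H_0>0$ such that, for **every** $H\ge H_0$, $M$ contains at least $cH$ closed connected immersed hypersurfaces of constant mean curvature $H$, with pairwise different images. Each is an $S^{n-1}$-bundle over the circle and bounds an immersed solid tube.

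They can be taken embedded if $M$ is not simply connected, or if $M$ has a nondegenerate simple closed geodesic.

In particular, every closed Riemannian three-manifold contains immersed CMC tori of every large mean curvature (pass to the orientation cover if necessary). If it is orientable and not simply connected, it contains embedded ones.

**Theorem B.** Let $\Omega\subset\mathbb R^{n+1}$ be any bounded convex domain with smooth boundary. There are $c,H_0>0$ such that, for every $H\ge H_0$, $\overline\Omega$ contains at least $cH$ distinct properly embedded hypersurfaces that are diffeomorphic to $[0,1]\times S^{n-1}$, have constant mean curvature $H$, and meet $\partial\Omega$ orthogonally.

To my knowledge, even the existence of one such tube was not known in this generality, in either theorem. Both follow from Theorem C below, whose nondegenerate, closed, three-dimensional case overlaps with [Ma]. I do not claim embeddedness for every metric on a simply connected manifold.

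### Method

The starting point is the work of Wei, Xu and Yang [WXY] on concentration layers for a semilinear Neumann problem. They modify Fermi coordinates so that a curved boundary becomes the flat ends of a long strip. Following del Pino, Kowalczyk and Wei [DKW], they then separate two unknowns from the rest: the normal displacement, and an oscillating mode that causes resonance.

We use their coordinates and this separation, but give the oscillating mode a finite amplitude by starting from an unduloid, as in [Ma]. Its local *phase* becomes a tangential displacement, treated together with the normal one. A flux estimate, in the spirit of [KKS], then gives a linear theory with no small divisors. We carry this out over a finite-dimensional family of curves and obtain a $C^1$-small perturbation of length whose critical points are CMC tubes. The use of a variational reduction to remove nondegeneracy follows [PX].

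## 2. Unduloids and the general theorem

Put $m=n-1$ and $\rho=m/H$. Write $\langle\cdot\rangle$ for the average over $\theta\in S^m\subset\mathbb R^n$.

### Unduloids

The hypersurface $(s,r(s)\theta)$ in $\mathbb R\times\mathbb R^n$ has mean curvature $m$ when $r$ is critical for
$$\int\Big(r^m\sqrt{1+r'^2}-\frac mn r^n\Big)ds.$$
For $d\in(0,1)$, let $r=r_d$ be the solution with $r(0)=d$ and $r'(0)=0$. These are the classical unduloids [HY]. The function $r$ is even and periodic, with least period $P(d)$. It satisfies $r''(0)>0$, $r'>0$ on $(0,P/2)$, and
$$\frac{r^m}{\sqrt{1+r'^2}}-\frac mn r^n=\tau(d):=d^m-\frac mn d^n>0. \tag{1}$$
The principal curvatures are $m/n+\tau r^{-n}$ and $m/n-m\tau r^{-n}$, so their maximum is $1/d$. If $\mathfrak a(d)$ is the above integral over one period, the first variation formula gives
$$\mathfrak a'(d)=\tau(d)P'(d). \tag{2}$$

The function $P$ is analytic. As $d\to1$, the unduloid tends to the unit cylinder and $P\to2\pi/\sqrt m$. As $d\to0$, it tends to a chain of spheres of radius $n/m$ and $P\to2n/m$. These limits differ, so the zeros of $P'$ in $(0,1)$ are isolated.

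Translations give the Jacobi fields
$$Z=(Z_0,Z_\perp)=(-r',\theta).$$
Over an interval $[0,L]$ with $L\in P\mathbb N$, the second variation among radial graphs is
$$Q(v,\dot v)=\int_0^L\big\langle a\,v_s\dot v_s+b\,(\nabla_\theta v\cdot\nabla_\theta\dot v-mv\dot v)\big\rangle\,ds, \tag{3}$$
where $a=r^m(1+r'^2)^{-3/2}$ and $b=r^{m-2}(1+r'^2)^{-1/2}$. Indeed, $a$ and $b$ are read off from the area integrand. The mixed term integrates by parts without boundary terms, because $r'=0$ at the ends. The zeroth-order coefficient is then determined by the fact that the components of $\theta$ are Jacobi fields.

Write $r_d(s)=\hat r(d,s/P(d))$, with $\hat r$ of period one in its second variable. Differentiating in $d$ gives a second rotationally symmetric Jacobi field,
$$\partial_dr=U+\mu sZ_0,\qquad \mu=P'/P, \tag{4}$$
where $U$ is even and $P$-periodic, and $U(0)=1$.

### Geodesics

We treat two cases together.

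* **Closed case.** $\Lambda$ is the Hilbert manifold of $H^1$ loops $\mathbb R/\mathbb Z\to M$.
* **Boundary case.** $B\subset M$ is a closed embedded hypersurface (compact, without boundary), and $\Lambda$ consists of the $H^1$ paths $[0,1]\to M$ with both ends on $B$.

We may replace $\Lambda$ by a union of its components. Let $E(c)=(\int_0^1|c'|^2)^{1/2}$. Its nonconstant critical points are closed geodesics, respectively geodesics orthogonal to $B$ at both ends. On constant-speed curves, $E$ equals the length $\ell$.

Call a nonempty compact set $K$ of critical points of length $\ell_0>0$ **persistent** if one of the following holds.

**(a)** $M$ is closed (complete suffices in the boundary case), $K$ consists of all critical points at level $\ell_0$, and
$$\ell_0=\inf_{X\in\mathcal X}\max_XE.$$
Here $\mathcal X$ is a family of compact sets invariant under deformations of $\Lambda$ that fix the constant curves.

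**(b)** $K$ is a Morse–Bott nondegenerate critical manifold. Examples are a nondegenerate orthogonal chord, and the circle of parametrizations of a nondegenerate closed geodesic.

In (a), $\Lambda$ is complete and $E$ satisfies the Palais–Smale condition at positive levels [K, G]. No structure is assumed on $K$.

**Theorem C.** Let $K$ be persistent, and let $I\subset(0,1)$ be a compact interval on which $P'\ne0$. There are $\rho_0,C>0$ with the following property. Suppose that $0<\rho<\rho_0$, $j\in\mathbb N$ and $d\in I$ satisfy
$$j\rho P(d)=\ell_0. \tag{5}$$
Then there is a smooth immersed tube $\Sigma$, of the form (9) below, with constant mean curvature $m/\rho$. In the boundary case it meets $B$ orthogonally along $\partial\Sigma$. Its largest principal curvature satisfies
$$|\rho\,\kappa_{\max}(\Sigma)-1/d|\le C\rho. \tag{6}$$
The tube lies within $C\rho$ of a curve $\gamma$ whose $C^2$-distance from $K$ tends to zero with $\rho$. If all curves in $K$ are embedded, then so is $\Sigma$.

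Equation (5) does not restrict $\rho$. When $I$ has nonempty interior, every small $\rho$ admits at least $c/\rho$ integers $j$ for which (5) has a solution $d\in I$.

## 3. A finite-dimensional family of curves

Fix $\beta\in C_c^\infty(0,\frac12)$ with $\beta\ge0$ and $\int\beta=1$. Let $N$ be a large integer. For a $C^2$ immersed curve $c(u)$, $0\le u\le1$, let $F_c$ be the span of the fields
$$\beta(Nu-i)\,e(u),\qquad 0\le i<N,$$
where $e$ is normal to $c$ and parallel for the normal connection. Set $\hat F_c=F_c\oplus\mathbb Rc'$ in the closed case, and $\hat F_c=F_c$ in the boundary case.

**Lemma 1.** For each large $N$ there is a finite-dimensional submanifold $\mathcal N\subset\Lambda$ containing $K$. It is a smooth family of smooth constant-speed curves, orthogonal to $B$ in the boundary case, with these properties.

1. The curvature vector $\kappa$ of each $\gamma\in\mathcal N$ belongs to $F_\gamma$.
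2. The $L^2$ pairing between $\hat F_\gamma$ and $T_\gamma\mathcal N$ is nondegenerate.
3. Near $K$ there is a smooth retraction $\pi$ of $\Lambda$ onto $\mathcal N$ such that
$$\operatorname{dist}(c,\pi c)\le C\,\|dE(c)|_{\ker d\pi}\|.$$
4. In case (b), $K$ is Morse–Bott nondegenerate for $\ell|_{\mathcal N}$.

*Proof.* Let $\nu_\gamma\subset T_\gamma\Lambda$ be the $L^2$-annihilator of $\hat F_\gamma$. If $\xi\in\nu_\gamma$, each component of $\xi_\perp$ in a parallel frame vanishes somewhere in each interval $[i/N,(i+1)/N]$. Hence, for $\gamma\in K$,
$$\|\xi_\perp\|_\infty^2\le N^{-1}\|\nabla_u\xi\|_2^2.$$
The tangential component has mean zero or vanishes at the ends. The Hessian of $E^2/2$ is $\|\nabla_u\xi\|_2^2+O(\|\xi_\perp\|_\infty^2)$. It is therefore uniformly coercive on $\nu_\gamma$ when $N$ is large.

On the Banach manifold of $C^2$ immersed curves in $\Lambda$, consider the equations
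$$\nabla_uc'=0\pmod{\hat F_c},\qquad c'\perp B\ \text{ at the ends},$$
omitting the second in the closed case. They hold on $K$. Their linearization there is the Jacobi operator modulo $\hat F_\gamma$, with its natural boundary operator. By Lax–Milgram and ODE regularity, this linearization is an isomorphism on $\nu_\gamma\cap C^2$.

The solutions near $K$ thus form a manifold $\mathcal N$. At $\gamma\in K$, its tangent space is the Hessian-orthogonal complement of $\nu_\gamma$. This gives (4), and gives (2) after shrinking $\mathcal N$. A relatively compact neighbourhood of $K$ in $\mathcal N$ is embedded in $\Lambda$.

In the closed case, if $\nabla_uc'$ has tangential part $\lambda c'$, then $(|c'|^2)'=2\lambda|c'|^2$. Periodicity forces $\lambda=0$. So in both cases the speed is constant and (1) holds. The curves and their parallel frames solve a smooth ODE with finitely many parameters, which gives the asserted smoothness.

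Finally, take a tubular neighbourhood of $\mathcal N$ with normal bundle $\nu$, coordinates $(\gamma,\xi)$ and projection $\pi$. Property (1) gives $\partial_\xi E(\gamma,0)=0$. Near $K$, coercivity gives $\partial_\xi E(\gamma,\xi)\xi\ge c\|\xi\|^2$. This proves (3). ∎

**Order of choices.** We first choose $N$. We then shrink $\mathcal N$ so that its curves are close to $K$ in a fixed high $C^k$ norm. Finally we take $\rho$ small. Until $N$ is fixed in Section 6, the constants $C$ are independent of $N,\rho,j$ and $\gamma$.

## 4. Tubes in boundary-adapted coordinates

### Coordinates

Parametrize $\gamma\in\mathcal N$ by arclength $t\in[0,\ell]$. Identify its normal spaces with $\mathbb R^n$ by a parallel frame. In the closed case, all objects are glued at the ends by the normal holonomy, an element of $O(n)$.

Let $\Psi^0(t,x)=\exp_{\gamma(t)}x$. In the closed case put $\Psi=\Psi^0$.

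In the boundary case, extend $\gamma$ slightly as a geodesic. Near the two ends, $B$ is given by $t=b_0(x)$ and $t=\ell+b_1(x)$. Orthogonality gives $b_i=O(|x|^2)$. Following [WXY], put
$$\Psi(t,x)=\Psi^0\Big(t+\big(1-\tfrac t\ell\big)b_0(x)+\tfrac t\ell\, b_1(x),\ x\Big).$$
The slices $t=0$ and $t=\ell$ now lie exactly in $B$.

In both cases the metric has the form
$$g=(1-2\kappa(t)\cdot x)\,dt^2+2\,(D(t)x)\cdot dx\,dt+|dx|^2+O(|x|^2) \tag{7}$$
for a matrix $D(t)$, with uniform bounds on all derivatives that we use.

Choose a compact interval $I'$ containing $I$ in its interior, on which $P'\neq0$. By (5), if $\mathcal N$ is small we can define $d_\gamma\in I'$ by
$$j\rho P(d_\gamma)=\ell(\gamma).$$
From now on $r,P,\tau,Z,Q$ refer to $d_\gamma$. Set $L=jP=\ell/\rho$ and $\mathcal C=[0,L]\times S^m$, glued in the closed case. Fields along $\gamma$ are evaluated at $t=\rho s$. Fix $\alpha\in(0,1)$. Hölder norms $\|\cdot\|_{k,\alpha}$ are taken in the variables $(s,\theta)$.

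### Separating the displacement

Choose $\chi\in C_c^\infty(-\frac12,1)$ with $\chi=1$ on $[0,\frac12]$ and $\sum_k\chi(\cdot-k)=1$. Put
$$\chi_k(s)=\chi(s/P-k),\qquad \beta_k(s)=\beta(s/P-k).$$
Here $k\in\mathbb Z/j$ in the closed case, and $1\le k\le j-1$ in the boundary case. For a function $v$ on $\mathcal C$, define $Av=(A_0v,A_\perp v)$ by
$$A_0v=\sum_k\chi_k\,\frac{\int\langle v\rangle\beta_k}{\int Z_0\beta_k},\qquad A_\perp v=n\langle v\theta\rangle.$$
The denominators are nonzero because $r'>0$ on $(0,P/2)$. The operator $A$ is uniformly bounded on $C^0$, and $Av(s)$ depends only on values of $v$ within bounded distance of $s$. Also $A_0Z_0=1$, except within one period of the ends in the boundary case.

We always write
$$\varphi=(\varphi_0,\varphi_\perp)=Av,\qquad w=v-\varphi\cdot Z,$$
and similarly $\dot\varphi,\dot w$ for a test function $\dot v$. This identifies functions $v$ with the pairs $(\varphi,w)$ satisfying
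$$\varphi_0\in\operatorname{span}\{\chi_k\},\qquad\langle w\theta\rangle=0,\qquad\int\langle w\rangle\beta_k=0\ \text{ for all }k. \tag{8}$$

Let $X\subset C^{2,\alpha}(\mathcal C)$ be the subspace on which $\int_0^L\eta\cdot\varphi\,ds=0$ for every $\eta\in\hat F_\gamma$. Put
$$\|v\|=\|\varphi'\|_{1,\alpha}+\|w\|_{2,\alpha}.$$
As in Lemma 1, on $X$ we have
$$\rho\|\varphi_0\|_\infty\le C\|v\|,\qquad \rho\|\varphi_\perp\|_\infty\le CN^{-1}\|v\|. \tag{P}$$
In particular, $\|\cdot\|$ is a complete norm on $X$.

### The functional

For small $v\in X$, set $R=r+w$ and define the tube
$$Y_v(s,\theta)=\Psi\big(\rho(s+\varphi_0),\ \rho(\varphi_\perp+R\theta)\big). \tag{9}$$
Replacing $R$ by $\sigma\in[0,R]$ gives an immersed solid tube. In the boundary case its ends lie in $B$, because $\varphi_0$ vanishes there.

The covector that annihilates the tangent space of $Y_v$ and equals one on $(0,\theta)$ has components
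$$Z^v_\perp=\theta-\frac{\nabla_\theta R}{R},\qquad Z_0^v=-\frac{R_s+\varphi_\perp'\cdot Z^v_\perp}{1+\varphi_0'}.$$
Thus $\|Z^v-Z\|_\infty\le C\|v\|$.

Counting area and volume with multiplicity, define
$$J(v)=\frac{\operatorname{Area}-(m/\rho)\operatorname{Vol}}{\rho^n|S^m|}=\int_0^L\langle\mathcal L\rangle\,ds.$$
With $y=(y_0,y_\perp)=(\rho s+\rho\varphi_0,\rho\varphi_\perp)$ and $g_\sigma=g(y_0,y_\perp+\rho\sigma\theta)$, the integrand is
$$\mathcal L=(1+\varphi_0')\Big(R^m\sqrt{\det g_R}\;|Z^v|_{g_R}-m\int_0^R\sigma^m\sqrt{\det g_\sigma}\,d\sigma\Big).$$
It is a smooth function of $(\theta,\rho,y,\varphi',R,\nabla R)$, including at $\rho=0$. By (7),
$$\mathcal L=\mathcal L^0(\theta,\varphi',R,\nabla R)\quad\text{when }\rho=0\text{ and }y_\perp=0, \tag{10}$$
where $\mathcal L^0$ is the Euclidean integrand.

Let $J^0$ be the Euclidean functional. For smooth $v$, the Euclidean tube associated with $\varepsilon v$ is the radial graph of $r+\varepsilon v+O(\varepsilon^2)$. The unduloid is critical, including at the ends. Hence
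$$DJ^0(0)=0,\qquad D^2J^0(0)=Q. \tag{11}$$

We also need the geometric first variation formula. Consider any variation of $Y_v$ that keeps the boundary on $B$. If its coordinate velocity is $\rho\,\xi$, put $\omega=\xi\cdot Z^v$. The variation of $J$ is $\mathfrak M(\omega)$, where $\mathfrak M$ is a finite measure on $\mathcal C$. Its interior density is a positive multiple of the mean curvature minus $m/\rho$. Its boundary density vanishes exactly where the contact is orthogonal. In particular,
$$DJ(v)\dot v=\mathfrak M(\dot w+\dot\varphi\cdot Z^v). \tag{12}$$

## 5. A linear estimate without resonance

A **load** is a functional
$$\Gamma(\dot v)=\int_0^L\Big(f\cdot\dot\varphi'+\rho\,e\cdot\dot\varphi+\langle h_0\dot w+h_1\cdot\nabla\dot w\rangle\Big)ds,$$
given together with its coefficients $f(s),e(s)\in\mathbb R\times\mathbb R^n$ and $h=(h_0,h_1)$. Its size is
$$|\Gamma|=\|f\|_{1,\alpha}+\|h\|_{1,\alpha}+\|e_0\|_{0,\alpha}+N^{-1}\|e_\perp\|_{0,\alpha}.$$

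**Lemma 2.** Let $\rho N$ be sufficiently small. For each load there is a unique $v\in X$ with $Q(v,\dot v)=\Gamma(\dot v)$ for all $\dot v\in X$. It satisfies $\|v\|\le C|\Gamma|$, with $C$ independent of $N$ and $\rho$.

*Proof.* As in [MP], split into spherical harmonics of degree $0$, degree $1$, and degree at least $2$. This splitting respects $Q$ and $X$.

**Degree at least two.** Here $\varphi=0$ and $-\Delta_\theta\ge2m+2$. By (3), $Q$ is uniformly coercive on $H^1$, so there is a unique weak solution. Test with $\exp(-\varepsilon\operatorname{dist}(s,s_0))\,v$ for a small fixed $\varepsilon$. This bounds the $H^1$ norm on each unit interval by $C|\Gamma|$. The interior data are bounded in $C^{0,\alpha}$ and the Neumann data in $C^{1,\alpha}$. Local Schauder estimates give the claim.

**Degree one.** Here $v=\varphi_\perp\cdot\theta$ and $w=0$. Drop the subscript $\perp$. The form
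$$Q=\frac1n\int a\,\varphi'\cdot\dot\varphi'$$
is positive definite under the constraints, so there is a unique weak solution.

Divide $[0,L]$ into $N$ equal cells. Subtract an element of $F_\gamma$ from $e$ so that $e$ has integral zero on each cell. This does not change $\Gamma$ on $X$. The primitive of $\rho e$ now vanishes at the cell endpoints, and its $C^{1,\alpha}$ norm is at most $C(N^{-1}+\rho)\|e\|_{0,\alpha}\le C|\Gamma|$. Integrating by parts and absorbing this primitive into $f$, we may assume $e=0$.

Put $p=a\varphi'/n-f$. The equation says that $p'\in F_\gamma$, and that $p=0$ at the ends in the boundary case. Hence $p=\sum_ip_i\zeta_i$, with constant vectors $p_i$ and
$$\zeta_i(s)=\int_{-\infty}^{Ns/L}\big(\beta(u-i)-\beta(u-i-1)\big)\,du.$$
In the boundary case $0\le i\le N-2$. In the closed case the indices are cyclic, with the holonomy understood. The constraints give $\int\varphi'\zeta_i=0$, that is,
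$$\int a^{-1}(p+f)\,\zeta_i\,ds=0.$$

This tridiagonal system for the $p_i$ is strictly diagonally dominant. Indeed, $\zeta_i=1$ on a half-cell, whereas each product $\zeta_i\zeta_{i\pm1}$ is at most $1/4$ and is supported in a half-cell. Divide the system by $L/N$ times the mean of the periodic function $a^{-1}$. As $\rho N\to0$, the diagonal entries are at least $\frac12-o(1)$, and the off-diagonal row sums are at most $\frac14+o(1)$.

Therefore $\max|p_i|\le C\|f\|_\infty$. The formula $\varphi'=n(p+f)/a$ gives the estimate.

**Degree zero.** In the closed case, subtract from $e_0$ its mean. This does not change $\Gamma$ on $X$, and it arranges $\Gamma(Z_0)=0$. We solve the equation against all test functions of $s$.

By the definition of $A_0$ and integration by parts, $\Gamma(\dot v)$ equals $\int\psi\dot v$ plus, in the boundary case, multiples of $\dot v(0)$ and $\dot v(L)$. These two coefficients and $\|\psi\|_{0,\alpha}$ are at most $C|\Gamma|$. Moreover we have the **flux estimate**
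$$\Big|\int_0^{s_1}\psi Z_0\,ds\Big|\le C|\Gamma|\qquad(0\le s_1\le L). \tag{13}$$
To see this, take $\dot v=\zeta Z_0$, where $\zeta$ is a cutoff supported in $(0,s_1)$ and equal to one except within unit distance of the endpoints. Then $\dot\varphi$ is bounded. The functions $\dot\varphi'$, $\dot w$ and $\dot w'$ are bounded and vanish outside bounded neighbourhoods of $0$ and $s_1$. Since $\rho L=\ell$, we get $|\Gamma(\dot v)|\le C|\Gamma|$, which proves (13).

We must solve $-(av')'-mbv=\psi$. Apply variation of constants to the solutions $Z_0$ and (4). Their Wronskian is $c_0=a(0)r''(0)>0$, and the result is
$$v=pZ_0+qU,\qquad v'=pZ_0'+q(U'+\mu Z_0),$$
$$q'=-\psi Z_0/c_0,\qquad p'=\mu q+\psi U/c_0. \tag{14}$$
By (13), $q=q(0)+O(|\Gamma|)$.

In the boundary case, $v'=pZ_0'(0)$ at both ends. The Neumann data therefore prescribe $p(0)$ and $p(L)$, both of size $O(|\Gamma|)$.

In the closed case, $\Gamma(Z_0)=0$ gives $q(L)=q(0)$, and we require $p(L)=p(0)$. The additive constant in $p$ is fixed by $\int\varphi_0=0$.

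In either case, integrate the equation for $p'$ over $[0,L]$ and divide by $L$. Since $\mu=P'/P$ is bounded away from zero, this determines $q(0)$ and gives $q(0)=O(|\Gamma|)$. Thus
$$\|q\|_\infty+\|p'\|_\infty\le C|\Gamma|.$$
On a bounded interval about any $s_0$, the function $v-p(s_0)Z_0$ is consequently $O(|\Gamma|)$ in $C^1$. By the equation, the same holds in $C^{2,\alpha}$. Now $A_0$ is local and $A_0Z_0=1$, except near the ends, where $p$ itself is $O(|\Gamma|)$. Hence $\|v\|\le C|\Gamma|$.

The same computation with $\Gamma=0$ gives uniqueness. In the closed case one uses that $Q(v,Z_0)=0$, and that $Z_0$ complements the degree-zero part of $X$. ∎

## 6. Reduction to a perturbation of length

**Lemma 3.** For a suitable fixed $N$ and all small $\rho$, there are $v_\gamma\in X$ and $\lambda_\gamma\in\hat F_\gamma$, depending smoothly on $\gamma\in\mathcal N$, such that
$$DJ(v_\gamma)\dot v=\rho\int_0^L\lambda_\gamma\cdot A\dot v\,ds\qquad\text{for all }\dot v\in C^{2,\alpha}(\mathcal C). \tag{15}$$
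They satisfy $\|v_\gamma\|\le C\rho$ and $\lambda_\gamma=-\tau\kappa+O(\rho)$.

*Proof.* The derivative $DJ(v)$ is the load with coefficients
$$f=\langle\partial_{\varphi'}\mathcal L\rangle,\qquad e=\langle\partial_y\mathcal L\rangle,\qquad h=(\partial_R\mathcal L,\partial_{\nabla R}\mathcal L).$$
Define another load, coefficient by coefficient, by
$$\mathcal R(v)\dot v=DJ(v)\dot v-DJ^0(0)\dot v-D^2J^0(0)(v,\dot v)+\rho\int\tau\kappa\cdot\dot\varphi_\perp\,ds.$$
The last term vanishes for $\dot v\in X$, because $\kappa\in F_\gamma$. By (11), the equation $DJ(v)=0$ on $X$ becomes
$$Q(v,\cdot)=-\mathcal R(v)\quad\text{on }X.$$

*The error.* By (10), the coefficients $f,h,e_0$ of $\mathcal R(0)$ are $O(\rho)$ in the required norms. For $e_\perp$, evaluate $\langle\partial_{y_\perp}\mathcal L\rangle$ at $\rho=0$ and $v=0$, using (7).

The off-diagonal term of (7) contributes an $O(n)$-invariant linear function of the vector $D(t)y_\perp$, hence zero. In the metric $z^2dt^2+|dx|^2$, the integrand is
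$$r^m\sqrt{z^2+r'^2}-\tfrac mn z\,r^n.$$
Its $z$-derivative at $z=1$ is $\tau$, by (1). So the diagonal term contributes $-\tau\kappa$, which cancels the last term of $\mathcal R$. Therefore
$$|\mathcal R(0)|\le C\rho.$$

*The Lipschitz bound.* For $v_1,v_2\in X$ of norm at most a small $\delta$, we claim that
$$|\mathcal R(v_1)-\mathcal R(v_2)|\le C(\delta+\rho+N^{-1})\|v_1-v_2\|. \tag{16}$$
Consider first the coefficients $f,h,e_0$ of $\mathcal R$. By (10) and Taylor's formula, their derivatives with respect to $\varphi',w,\nabla w$ and $y_0$ are $O(\delta+\rho)$ in $C^{1,\alpha}$. Their derivatives with respect to $y_\perp$ are bounded.

By (P), the difference of the two functions $y_0$ has $C^{1,\alpha}$ norm at most $C\|v_1-v_2\|$. For $y_\perp$ the bound is $C(N^{-1}+\rho)\|v_1-v_2\|$. Finally, $e_\perp$ has a bounded Lipschitz constant and carries the weight $N^{-1}$. This proves (16).

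Fix $N$ large and $\delta$ small. Lemma 2 and the contraction principle give a solution $v_\gamma$, unique in the $\delta$-ball, with $\|v_\gamma\|\le C\rho$. Equation (15) is the Lagrange multiplier rule. From now on constants may depend on $N$.

For smooth dependence, use the variable $u=s/L$ and identify the normal bundles of nearby curves by smoothly varying isometries. The equations and the finitely many constraints then depend smoothly on $\gamma$. The implicit function theorem applies, by Lemma 2 and (16).

*The multiplier.* The coefficients of $DJ(v_\gamma)$ satisfy
$$e_0=O(\rho),\qquad e_\perp=-\tau\kappa+O(\rho),\qquad f_\perp=O(\rho).$$
For the last estimate, note that the Euclidean value of $f_\perp$ on the unduloid is an $O(n)$-invariant vector. Testing (15) with $\eta(\rho s)\cdot\theta$, for $\eta\in F_\gamma$, gives $\lambda_\perp=-\tau\kappa+O(\rho)$. In the closed case, testing with $Z_0$ gives $\lambda_0=O(\rho)$. ∎

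**Proposition 4.** There is a smooth function $\ell_{\rho,j}$ on $\mathcal N$ with
$$\|\ell_{\rho,j}-\ell\|_{C^1(\mathcal N)}\le C\rho,$$
such that at each of its critical points $\gamma$ the tube $Y_{v_\gamma}$ has constant mean curvature $m/\rho$. In the boundary case the tube also meets $B$ orthogonally.

*Proof.* Write $v=v_\gamma$ and $\lambda=\lambda_\gamma$, and let $|\lambda|$ denote the supremum norm. Put
$$\mathcal K\dot v=A\dot v\cdot(Z^v-Z).$$
This operator has norm $O(\rho)$ on $C^0(\mathcal C)$. By (12), (15) and density,
$$\mathfrak M\big((1+\mathcal K)\dot v\big)=\rho\int\lambda\cdot A\dot v\,ds$$
for all continuous $\dot v$. Inverting $1+\mathcal K$ gives
$$\mathfrak M(\omega)=\rho\int_0^L\lambda\cdot A\omega\,ds+O\big(\rho|\lambda|\,\|\omega\|_\infty\big). \tag{17}$$
In particular, $\lambda=0$ implies $\mathfrak M=0$, which is the desired geometric conclusion.

Set $T(\gamma)=\rho J(v_\gamma)$. We claim that, for unit vectors $V\in T_\gamma\mathcal N$,
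$$dT(V)=\int_0^\ell\lambda\cdot V\,dt+O(\rho|\lambda|). \tag{18}$$

Take a path $\gamma_\varepsilon$ in $\mathcal N$ with velocity $V$. Use $u=s/L$ and the isometric identifications from Lemma 3. In these variables the conditions (8) do not depend on $\varepsilon$. The velocity of the tube at fixed $(u,\theta)$ is the sum of two parts.

The first part comes from $\partial_\varepsilon(\varphi,w)$. This pair satisfies (8), so by (15) its contribution to $dT(V)$ is
$$\rho\ell\int_0^1\lambda\cdot\partial_\varepsilon\varphi\,du.$$
Extend $\lambda$ to a family $\eta_\varepsilon\in\hat F_{\gamma_\varepsilon}$ with $|\partial_\varepsilon\eta|\le C|\lambda|$. Differentiating the constraint $\int\eta_\varepsilon\cdot\varphi_\varepsilon\,du=0$ bounds this contribution by $C|\lambda|\,\rho\|\varphi\|_\infty$. By (P) and Lemma 3, it is $O(\rho|\lambda|)$.

The second part comes from differentiating
$$\Psi_\varepsilon\Big(\ell_\varepsilon u+\rho\varphi_0,\ \rho\varphi_\perp+\rho\big(\hat r(d_{\gamma_\varepsilon},ju)+w\big)\theta\Big)$$
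with $\varphi$ and $w$ frozen. This variation keeps the boundary on $B$. The fast variable $ju$ does not move, $\partial_\varepsilon d_{\gamma_\varepsilon}$ is bounded, and $\rho\varphi=O(\rho)$. So the coordinate velocity is $V+O(\rho)$, and the contribution to $dT(V)$ is
$$\mathfrak M\big(V\cdot Z+O(\rho)\big).$$
We have $A_\perp(V\cdot Z)=V_\perp$. In the closed case $A_0(V\cdot Z)=V_0+O(\rho)$, while in the boundary case $\lambda_0=0$. Now (17) proves (18).

If $dT=0$, then (18) and Lemma 1(2) give $|\lambda|\le C\rho|\lambda|$. Hence $\lambda=0$.

It remains to compare $T$ with length. Since $d\ell(V)=-\int\kappa\cdot V\,dt$, Lemma 3 and (18) give
$$dT=\tau(d_\gamma)\,d\ell+O(\rho).$$
Define $W$ by $W(j\rho P(z))=j\rho\,\mathfrak a(z)$ for $z\in I'$. By (10) and Lemma 3, $T=W(\ell)+O(\rho)$. By (2), $W'(j\rho P(z))=\tau(z)$. Thus $W'$ is bounded above and away from zero, and $W''$ is bounded, uniformly in $\rho$ and $j$. The function $\ell_{\rho,j}=W^{-1}\circ T$ has the required properties. ∎

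## 7. Proofs of the theorems

### Proof of Theorem C

We first find a critical point $\gamma$ of $\ell_{\rho,j}$ such that $\ell(\gamma)=\ell_0+O(\rho)$ and $\gamma$ approaches $K$ as $\rho\to0$.

**Case (a).** Choose a small open neighbourhood $\mathcal U$ of $K$ in $\Lambda$. Choose a smooth cutoff $\zeta$, with bounded derivative, that equals one near $\overline{\mathcal U}$. Since $K$ is compact, we can arrange that on $\operatorname{supp}\zeta$ Lemma 1(3) holds, $d\pi$ is bounded, and $\pi$ takes values in a compact subset of $\mathcal N$. Define
$$G=E+\zeta\cdot(\ell_{\rho,j}-\ell)\circ\pi.$$
Proposition 4 gives $|G-E|+\|dG-dE\|\le C\rho$.

The min–max value of $G$ over $\mathcal X$ is therefore $\ell_0+O(\rho)$. The deformation lemma gives a sequence $c_i$ along which $G$ tends to this value and $dG(c_i)\to0$.

By the Palais–Smale condition for $E$, there is $\delta>0$ such that
$$\|dE\|\ge\delta\quad\text{on }\{|E-\ell_0|\le\delta\}\setminus\mathcal U.$$
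For small $\rho$, it follows that $c_i\in\mathcal U$ for all large $i$. There $dG=dE$ on $\ker d\pi$, so Lemma 1(3) gives $\operatorname{dist}(c_i,\pi c_i)\to0$.

A subsequence thus converges to a critical point $\gamma\in\mathcal N\cap\overline{\mathcal U}$ of $G$. Near $\gamma$ we have $G|_{\mathcal N}=\ell_{\rho,j}$, so $\gamma$ is critical for $\ell_{\rho,j}$. Moreover $E(\gamma)=\ell_0+O(\rho)$ and $\|dE(\gamma)\|\le C\rho$. The Palais–Smale condition shows that $\gamma$ approaches $K$.

**Case (b).** By Lemma 1(4), a small tubular neighbourhood of $K$ in $\mathcal N$ isolates $K$ for the gradient flow of $\ell$. Its Conley index is the Thom space of the negative bundle, which has nonzero mod $2$ homology. By continuation [C], for small $\rho$ this neighbourhood contains a nonempty compact invariant set of the gradient flow of $\ell_{\rho,j}$. It therefore contains a critical point $\gamma$. Nondegeneracy gives
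$$\operatorname{dist}(\gamma,K)\le C|d\ell(\gamma)|\le C\rho.$$

**Conclusion.** In both cases Proposition 4 gives a CMC tube $\Sigma=Y_{v_\gamma}$, which is smooth by elliptic regularity. Since $\ell(\gamma)=\ell_0+O(\rho)$, we have $d_\gamma=d+O(\rho)$.

Rescale by $1/\rho$. On every bounded $s$-interval, $\Sigma$ is $O(\rho)$-close in $C^2$ to a translate of the unduloid $r_{d_\gamma}$. The metric there is $O(\rho)$-close in $C^1$ to the Euclidean one. This proves (6). By (P), $\Sigma$ lies within $C\rho$ of $\gamma$.

If the curves in $K$ are embedded, compactness shows that $\Psi$ is injective on a tube of uniform radius for all $\gamma$ near $K$. The map $(s,x)\mapsto(s+\varphi_0,\varphi_\perp+x)$ is also injective. Hence $\Sigma$ is embedded. ∎

### Counting

Fix $I$ with nonempty interior. For every small $\rho$, the integers $j$ allowed by (5) fill an interval of length at least $c/\rho$. The corresponding parameters satisfy
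$$|d_j-d_{j'}|\ge c\rho|j-j'|.$$
Keep only the multiples of a large fixed integer. By (6), the remaining tubes have pairwise different values of $\kappa_{\max}$, and there are at least $c'/\rho$ of them.

These tubes have different images. Indeed, suppose two compact immersed hypersurfaces have the same image. By Baire's theorem, every open piece of one contains an open piece of the other. On such a piece their principal curvatures agree, with the orientation fixed by $H>0$. By continuity they have the same $\kappa_{\max}$.

### Proof of Theorem A

The Lyusternik–Fet min–max construction [K] gives a positive min–max value of $E$ on the loop space of any closed manifold. So a persistent set of type (a) exists. Theorem C and the counting argument give the immersed statement.

If $M$ is not simply connected, let $\Lambda$ consist of the noncontractible loops, and let $\mathcal X$ be the family of its one-point subsets. Then $K$ is the set of shortest noncontractible loops. Each is simple: otherwise it splits into two shorter loops, one of which is noncontractible. The tubes are therefore embedded.

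If $M$ has a nondegenerate simple closed geodesic, use case (b). ∎

### Proof of Theorem B

Take $M=\mathbb R^{n+1}$ and $B=\partial\Omega$, and let $\Lambda^0$ be the set of constant paths. Straightening paths shows that $(\Lambda,\Lambda^0)$ is homotopy equivalent to $(S^n\times S^n,\text{diagonal})$. This pair has a nonzero homology class in degree $2n$.

Let $\mathcal X$ consist of the supports of the relative cycles representing this class. Paths of sufficiently small energy deform into $\Lambda^0$, so the min–max value is positive. We obtain a persistent set $K$ of segments orthogonal to $\partial\Omega$ at both ends.

By convexity and orthogonality, these segments lie in $\Omega$ apart from their endpoints. For $\gamma$ near $K$, the map $\Psi$ therefore sends $(0,\ell)\times\{|x|<\delta\}$ into $\Omega$, for a uniform $\delta>0$. The tubes of Theorem C are properly embedded, and the counting argument finishes the proof. ∎

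### Nearly round tubes without gaps

**Corollary.** Let $K$ be persistent, for example a nondegenerate closed geodesic as in [MP]. For every sufficiently small $\rho$ there is a tube of constant mean curvature $m/\rho$, such that these tubes condense to $K$ and, after rescaling by $1/\rho$, converge locally in $C^2$ to the round unit cylinder (a half-cylinder at a free boundary).

*Proof.* The zeros of $P'$ are isolated, so there are admissible intervals $I_i$, with nonempty interior, that tend to $1$. Choose $\rho_i\downarrow0$ so fast that, for $\rho<\rho_i$, equation (5) is solvable in $I_i$, Theorem C applies, and all its errors are below $1/i$. Use $I_i$ when $\rho_{i+1}\le\rho<\rho_i$. ∎

These tubes need not depend continuously on $\rho$ or form a foliation, so this is consistent with the bifurcation described in [MP].
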